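# On the $K$-theory of free ring spectra without connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Dundas–Goodwillie–McCarthy theorem for finite graded extensions of arbitrary ring spectra, with no connectivity hypothesis. It uses a delooping of Dundas and McCarthy's topological cyclic homology, which has the usual profinite completion on connective rings. As a consequence, the reduced $K$-theory of every free ring spectrum and the Nil-groups of every ring are given by trace invariants.

*2020 Mathematics Subject Classification.* Primary 19D55; Secondary 19D10, 19D35.

## 1. Introduction and statement of results

For a spectrum $M$, let $T(M)=\bigoplus_{q\ge0}M^{\otimes q}$ be the free ring spectrum on $M$. If $X$ is a connected pointed space, then $T(\Sigma^\infty X)$ is the spherical group ring of $\Omega\Sigma X$, and its $K$-theory is Waldhausen's $A(\Sigma X)$. This was determined in [CCGH], with a corrected proof by Ogle [O].

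**Theorem** (Carlsson–Cohen–Goodwillie–Hsiang, Ogle). *If $M=\Sigma^\infty X$ with $X$ connected, then*
$$\widetilde K(T(M))\simeq \Sigma\bigoplus_{q\ge1}(M^{\otimes q})_{hC_q}.$$

Here and below, a tilde denotes the fibre of the map induced by the augmentation. We write $\mathbb K$ for nonconnective $K$-theory. Ring spectra are $E_1$, and gradings on them are by nonnegative weights, independent of homotopical degree.

The role of connectivity can be seen from a theorem of Land and Tamme [LT2, Theorem D], which extends one of Lindenstrauss and McCarthy [LM]. For every ring spectrum $R$ and bimodule $M$,
$$\widetilde{\mathbb K}(T_R(M))\simeq\Sigma\,\widetilde{\mathbb K}(R\oplus\Sigma^{-1}M),\tag{1}$$
and likewise for every localizing invariant. If $R$ and $\Sigma^{-1}M$ are connective, the Dundas–Goodwillie–McCarthy theorem [DGM] computes the right side by topological cyclic homology. One degree lower, this is false. For $M=R$ the left side is Bass's $NK(R)$, which vanishes for $R=\mathbb Q$, whereas $\widetilde{TC}(\mathbb Q[t])\neq0$.

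We remove the connectivity hypothesis by changing the way $TC$ is extended beyond connective rings. Following Dundas–McCarthy [DM] and Blumberg–Mandell [BM], we apply $TC$ to the categories in the $S_\bullet$-construction, using only the connective covers of their mapping spectra. We make the result commute with filtered colimits, and deloop it with the Karoubi–Wagoner suspension. This gives a functor $TC^+$ which factors the cyclotomic trace:
$$\mathbb K\longrightarrow TC^+\longrightarrow TC .$$
On connective ring spectra the second map is a profinite equivalence. Rational cyclic homology $HC$ has an analogous variant $HC^+$, equal to $HC$ on connective ring spectra. The main result is

**Theorem A.** *Let $A=\bigoplus_{j\ge0}A_j$ be a graded ring spectrum which is perfect as a right $A_0$-module, or a filtered colimit of such graded ring spectra. Then the square*
$$\begin{array}{ccc}\mathbb K(A)&\longrightarrow&TC^+(A)\\ \downarrow&&\downarrow\\ \mathbb K(A_0)&\longrightarrow&TC^+(A_0)\end{array}$$
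*is cartesian, and $\widetilde{\mathbb K}(A)\otimes\mathbb Q\simeq\Sigma\,\widetilde{HC}{}^+(A)$.*

Neither $A$ nor $A_0$ need be bounded below. The theorem applies to $\mathbb S\oplus M$ for every spectrum $M$, and to $R[x]/x^n$ for every $R$ and every degree of $x$.

For an exact endofunctor $\alpha$ of a stable category $\mathcal C$, consider the category of pairs $(P,\ f:P\to\alpha P)$. Let $\mathrm{Nil}(\mathcal C;\alpha)$ be the thick subcategory generated by the pairs $(P,0)$. It is augmented by forgetting $f$.

**Theorem B.**

1. *Let $M$ be a filtered colimit of $R$-bimodules that are perfect as right modules. Then*
$$\widetilde{\mathbb K}(T_R(M))\simeq\Sigma\,\widetilde{TC}{}^+(R\oplus\Sigma^{-1}M).$$
*This covers $T(M)$ for every spectrum $M$, and the Bass and Farrell Nil-groups of every ring.*
2. *Let $A$ be any graded ring spectrum, $\mathcal G$ its category of perfect $\mathbb Z$-graded modules, and $\alpha$ the shift of weights. Then*
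$$\widetilde{\mathbb K}(A)\simeq\Sigma\,\widetilde{TC}{}^+(\mathrm{Nil}(\mathcal G;\alpha)).$$
*This covers $T_R(M)$ for all $R$ and $M$, and hence all Waldhausen Nil-groups.*

Next, let $H_n\subset\mathbb P^n$ be the hyperplane $x_0+\dots+x_n=0$. For an associative ring $R$, define
$$LTC(R)=\operatorname*{colim}_{[n]\in\Delta_{\rm inj}^{op}}\operatorname{cofib}\big(TC^+(\mathbb P^n_R\text{ on }H_n)\to TC^+(\mathbb P^n_R)\big).$$

**Theorem C.** *For every associative ring $R$ there is a natural cartesian square*
$$\begin{array}{ccc}\mathbb K(R)&\longrightarrow&TC^+(R)\\ \downarrow&&\downarrow\\ KH(R)&\longrightarrow&LTC(R).\end{array}$$

For commutative rings such a square is obtained from the cdh topology ([KST], [LT1]). Theorem C is a substitute which needs no commutativity.

Finally we give explicit formulas. Put $R[t_d]=R\otimes T(\mathbb S^d)$. A *primitive necklace* is a nonempty cyclic word which is not a proper power.

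**Theorem D.**

1. *Let $M=\bigoplus_{i\in I}\mathbb S^{d_i}$ with $d_i\in\mathbb Z$. For every ring spectrum $R$,*
$$\widetilde{\mathbb K}(R\otimes T(M))\simeq\bigoplus_w\widetilde{\mathbb K}(R[t_{|w|}]).$$
*Here $w$ runs over the primitive necklaces in $I$, and $|w|$ is the sum of the degrees of the letters. If $R$ is a regular noetherian ring, the terms with $|w|\le0$ vanish.*
2. *For every spectrum $M$,*
$$\widetilde{\mathbb K}(T(M))\otimes\mathbb Q\simeq\Sigma\,\tau_{\ge1}\bigoplus_{q\ge1}(M^{\otimes q})_{hC_q}\otimes\mathbb Q .$$

Part (1) is deduced from the Farrell–Jones theorem of [BKW] and is independent of Theorem A. Part (2) uses both.

The closest earlier extensions of the Dundas–Goodwillie–McCarthy theorem are due to Elmanto–Sosnilo [ES], Levy [Le] and Levy–Sosnilo [LS]. They keep the usual $TC$ and assume a weight structure or a weakened form of one. Nil-groups were computed by trace methods for truncated polynomial algebras in [HM], and for commutative $\mathbb Q$-algebras in [CHWW]. Dundas [D] proved dévissage for the Dundas–McCarthy theory of abelian categories. Theorem 1 below can be read as a dévissage theorem with no abelian or regularity hypothesis.

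Our proof takes the connective theorem as input. It combines it with Higman's linearization trick and with the use of compact source categories and Calkin-type targets, an idea from Efimov's study of localizing motives [Ef]. We do not treat non-split extensions, and we do not obtain a closed integral formula for $TC^+(\mathbb S\oplus M)$ when $M$ is not connective.

In Section 2 we construct $TC^+$ and show that unipotent automorphisms act trivially on the fibre of the trace. In Section 3 we show that the homotopy which scales the grading is represented, after one suspension, by a unipotent automorphism. The four theorems are deduced in §§3.3–3.4.

## 2. Background

### 2.1 Stable categories and additive invariants

Let $\mathrm{Cat}$ be the ∞-category of small idempotent complete stable ∞-categories. It is compactly generated, and its filtered colimits are computed on underlying ∞-categories. Its tensor product preserves colimits and Karoubi sequences in each variable [BGT]. We write $\mathrm{Fun}$ for exact functors and $\mathrm{map}$ for mapping spectra. Invariants of a ring spectrum are those of its category of perfect right modules.

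Put $\mathcal C[t]=\mathcal C\otimes\mathrm{Perf}(\mathbb S[t])$. This category is generated by the *constant* objects $X[t]$, and
$$\mathrm{map}(X[t],Y[t])=\bigoplus_{j\ge0}\mathrm{map}(X,Y)\,t^j.$$
There are evaluation functors $\mathrm{ev}_0,\mathrm{ev}_1:\mathcal C[t]\to\mathcal C$.

**Lemma 1.** *Let $\mathcal D$ be a compact object of $\mathrm{Cat}$.*

1. *$\mathrm{Fun}(\mathcal D,-)$ preserves filtered colimits.*
2. *Every $F:\mathcal D\to\mathcal X$ is a compact object of $\mathrm{Fun}(\mathcal D,\mathrm{Ind}\,\mathcal X)$.*
3. *The functor $\mathrm{Fun}(\mathcal D,\mathcal X)[t]\to\mathrm{Fun}(\mathcal D,\mathcal X[t])$ is fully faithful.*

*Proof.* For (1), the space of $n$-simplices of $\mathrm{Fun}(\mathcal D,\mathcal X)$ is $\mathrm{Map}(\mathcal D,\mathcal X^{\Delta^n})$, which preserves filtered colimits in $\mathcal X$.

For (2), given $G:\mathcal D\to\mathrm{Ind}\,\mathcal X$, let $\mathcal X_G\in\mathrm{Cat}$ be the category of triples $(x\in\mathcal X,\ d\in\mathcal D,\ x\to Gd)$. Since each $x$ is compact, $G\mapsto\mathcal X_G$ preserves filtered colimits. The space of transformations $F\to G$ is the fibre over $(F,\mathrm{id})$ of
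$$\mathrm{Map}(\mathcal D,\mathcal X_G)\to\mathrm{Map}(\mathcal D,\mathcal X\times\mathcal D).$$
It therefore preserves filtered colimits in $G$.

For (3), it suffices to check constant objects. In $\mathrm{Fun}(\mathcal D,\mathcal X[t])$ we have $\mathrm{map}(F[t],G[t])=\mathrm{map}(F,\bigoplus_jG\,t^j)$. By (2), this is $\bigoplus_j\mathrm{map}(F,G)\,t^j$. ∎

All functors to spectra are assumed to preserve finite products. A functor $H$ on $\mathrm{Cat}$ is *finitary* if it preserves filtered colimits. It is *additive* if $H(F)=H(F')+H(F'')$ on homotopy groups for every cofibre sequence of exact functors $F'\to F\to F''$. An additive functor takes semiorthogonal decompositions to direct sums.

Connective $K$-theory has the following universal property [BGT, §10]. For $H$ finitary and additive, evaluation at the sphere gives
$$\mathrm{map}(K,H)\simeq H(\mathrm{Sp}^\omega).\tag{2}$$

Let $W=\bigoplus_{\mathbb N}\mathbb S$, and let $\ell$ be the thick subcategory of spectra generated by $W$. Let $\mu$ be the idempotent completion of $\ell/\mathrm{Sp}^\omega$. It is generated by $W$, whose endomorphism spectrum in $\mu$ is the cofibre of
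$$\operatorname*{colim}_n\mathrm{map}(W,\mathbb S^{\oplus n})\to\mathrm{map}(W,W).$$
Hence $\mu$ is the category of perfect modules over a connective ring spectrum.

Write $\ell\mathcal C=\mathcal C\otimes\ell$ and $\mu\mathcal C=\mathcal C\otimes\mu$. Tensoring with $W$ is an Eilenberg swindle on $\ell\mathcal C$, so $H(\ell\mathcal C)=0$ for every $H$. The Karoubi sequence $\mathcal C\to\ell\mathcal C\to\mu\mathcal C$ therefore gives a natural map
$$s:H(\mathcal C)\to\Omega H(\mu\mathcal C).$$
It is an equivalence if $H$ is localizing. In particular $\mathbb K(\mathcal C)\simeq\operatorname{colim}_m\Omega^mK(\mu^m\mathcal C)$.

### 2.2 The functors $E^+$

For $\mathcal C\in\mathrm{Cat}$, let $\mathcal C^\oplus$ be the underlying additive ∞-category. Its mapping spectra are the connective covers of those of $\mathcal C$. The functor $\mathcal C\mapsto\mathcal C^\oplus$ has a left adjoint, the idempotent complete stable envelope. We evaluate $K$, $THH$ and $TC$ on additive categories through this envelope.

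We use the integral $TC$ of [NS]. The symbols $HC$, $HC^-$ and $HP$ denote the homotopy orbits, homotopy fixed points and Tate construction of the circle action on $THH\otimes\mathbb Q$.

For $F:\mathrm{Cat}\to\mathrm{Sp}$, put $\sigma F(\mathcal C)=\Omega|F(S_\bullet\mathcal C)|$. The 1-skeleton gives a map $F\to\sigma F$, which is an equivalence if $F$ is additive. The 2-skeleton shows that the additivity relation holds after composing with this map, as in [W, §1.3]. Hence $\operatorname{colim}_k\sigma^kF$ is additive.

**Definition 1.** Let $E$ be a functor from small additive ∞-categories to spectra.

- $E^S$ is $\operatorname{colim}_k\sigma^kF$, where $F(\mathcal C)=E(\mathcal C^\oplus)$.
- $E^c$ is the finitary functor which agrees with $E^S$ on compact categories.
- $E^+(\mathcal C)=\operatorname{colim}_m\Omega^mE^c(\mu^m\mathcal C)$, the colimit being taken along $s$.

By Lemma 1(1), a cofibre sequence of functors out of a compact category factors through a compact category. So $E^c$ and $E^+$ are finitary and additive. The construction $E\mapsto E^+$ preserves fibre sequences and commutes with rationalization.

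If $L$ is a localizing invariant, the counit $L(\mathcal C^\oplus)\to L(\mathcal C)$ extends to a natural map $L^+\to L$, since $L$ is additive and $s$ is an equivalence for $L$.

**Proposition 1.**

1. *$K^+\simeq\mathbb K$. The cyclotomic trace therefore factors as $\mathbb K\to TC^+\to TC$.*
2. *If $R$ is connective, then $TC^+(R)/p\to TC(R)/p$ is an equivalence for all primes $p$, and so is $HC^+(R)\to HC(R)$.*

*Proof.* For an idempotent complete additive category $\mathcal A$, the spectrum $K(\mathcal A)$ is the group completion of $\mathcal A^\simeq$. Group completion commutes with realization, and $|(S_\bullet\mathcal C)^\simeq|$ is connected. Hence $\Omega|K((S_\bullet\mathcal C)^\oplus)|$ is Waldhausen's $K(\mathcal C)$. This is already additive and finitary, so $K^c\simeq K$. Part (1) follows.

The functor $THH^S$ is finitary and takes values in connective cyclotomic spectra. It is the connective theory $WTHH^\Gamma$ of Blumberg and Mandell. Their sphere theorem [BM, §3.4] says that
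$$THH^S(\mathrm{Perf}\,R)\to THH(R)$$
is an equivalence when $R$ is connective.

Now $TC/p$ preserves colimits of connective cyclotomic spectra [CMM, §2]. Hence $TC^c/p\simeq TC(THH^S)/p$, and this agrees with $TC/p$ on connective ring spectra. Each $\mu^m\mathrm{Perf}(R)$ is the category of perfect modules over a connective ring spectrum, and $s$ is an equivalence for $TC$. This proves (2) for $TC$. The argument for $HC$ is the same, since homotopy orbits preserve colimits. ∎

### 2.3 Unipotent automorphisms

Let $B_m$ be obtained from the free ring spectrum $\mathbb S[z]$ by attaching an $E_1$-cell to kill $z^m$. It is connective, $\pi_0B_m=\mathbb Z[z]/z^m$, and $z\mapsto0$ extends to an augmentation $B_m\to\mathbb S$.

Let $\mathcal P_m$ be the additive category of finitely generated free $B_m$-modules. For an additive category $\mathcal A$, the tensor product of additive categories $\mathcal A\otimes\mathcal P_m$ has the objects of $\mathcal A$ and the mapping spectra $\mathcal A(x,y)\otimes B_m$.

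**Definition 2.** $E$ is *nil-invariant* if $E(\mathcal A\otimes\mathcal P_m)\to E(\mathcal A)$ is an equivalence for all $\mathcal A$ and all $m\ge1$.

We need three examples:
$$\operatorname{fib}(K\to TC),\qquad\operatorname{fib}(K\otimes\mathbb Q\to HC^-),\qquad HP.\tag{3}$$
To see that these are nil-invariant, first put $\mathbb K$ in place of $K$. Each functor is then a localizing invariant which inverts $R\to\pi_0R$ for connective $R$. This is the content of the theorems of Dundas–Goodwillie–McCarthy and Goodwillie ([DGM], [Ra], [G]; see [LT1, §3]).

By [ES, Theorem 1.0.4], such an invariant inverts every additive functor which is essentially surjective and, on homotopy categories, is full with nilpotent kernel ideal. The functor $\mathcal A\otimes\mathcal P_m\to\mathcal A$ is of this kind. It also induces isomorphisms on negative $K$-groups, by [BGT, Theorem 9.53] and their classical invariance under nilpotent ideals. So $\mathbb K$ may be replaced by $K$.

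An automorphism $u$ of an exact functor $G:\mathcal D\to\mathcal X$ is a loop in $\mathrm{Map}(\mathcal D,\mathcal X)$. For any $H$ it gives a loop in $\mathrm{Map}(H\mathcal D,H\mathcal X)$. Translating this loop to the zero map, we obtain
$$u_*:\pi_nH(\mathcal D)\to\pi_{n+1}H(\mathcal X).$$

**Proposition 2.** *Let $E$ be nil-invariant and $\mathcal D$ compact. If $\nu\in\pi_0\mathrm{map}(G,G)$ is nilpotent, then $(1-\nu)_*=0$ for $H=E^c$.*

*Proof.* Say $\nu^m=0$. By Lemma 1(1), the functor $G$, the map $\nu$ and this relation descend to a compact category mapping to $\mathcal X$. So it suffices to prove the statement for $H=E^S$.

A nullhomotopy of $\nu^m$ gives an additive functor $\mathcal P_m\to\mathrm{Fun}(\mathcal D,\mathcal X)$ taking $B_m$ to $G$ and $z$ to $\nu$. This induces additive functors
$$(S^{(k)}_\bullet\mathcal D)^\oplus\otimes\mathcal P_m\to(S^{(k)}_\bullet\mathcal X)^\oplus,$$
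compatibly with the simplicial operators and with $k$. Put $E_m(\mathcal A)=E(\mathcal A\otimes\mathcal P_m)$. We obtain a map $\psi:E_m^S(\mathcal D)\to E^S(\mathcal X)$.

Tensoring with objects of $\mathcal P_m$ gives a map
$$\iota:\mathcal P_m^\simeq\to\mathrm{Map}(E^S\mathcal D,E_m^S\mathcal D).$$
The loop defining $(1-\nu)_*$ is $\psi\circ\iota(1-z)$.

The augmentation of $B_m$ induces an equivalence $\varepsilon:E_m^S\to E^S$, because $E$ is nil-invariant. It sends $1-z$ to $1$, so $\varepsilon\circ\iota(1-z)$ is a trivial loop. Hence $\iota(1-z)$ is trivial. ∎

## 3. The trace

### 3.1 Linearization of homotopies

**Lemma 2.** *If $K_0(\mathcal Y[t])=0$, then every object of $\mathcal Y[t]$ is the cofibre of a map*
$$a-tb:X[t]\to Y[t],$$
*where $a,b:X\to Y$ are maps in $\mathcal Y$.*

*Proof.* Let $\mathrm{Kr}(\mathcal Y)$ be the category of pairs of parallel maps $(a,b)$ in $\mathcal Y$. Its Ind-completion is $\mathrm{Kr}(\mathrm{Ind}\,\mathcal Y)$. The category $\mathrm{Ind}(\mathcal Y[t])$ consists of objects $N\in\mathrm{Ind}\,\mathcal Y$ with an endomorphism $t_N$.

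The functor $\lambda(a,b)=\operatorname{cofib}(a-tb)$ is left adjoint to $N\mapsto(t_N,\mathrm{id}_N)$. This right adjoint is fully faithful, and its image consists of the pairs with $b$ invertible. For $Z\in\mathcal Y$ we have
$$\mathrm{map}((\mathrm{id}_Z,0),(a,b))\simeq\mathrm{map}(Z,\operatorname{fib}b).$$
So the image is the right orthogonal of the compact objects $(\mathrm{id}_Z,0)$.

By Neeman's localization theorem [N], $\lambda$ identifies a Verdier quotient of $\mathrm{Kr}(\mathcal Y)$ with a dense stable subcategory of $\mathcal Y[t]$. By Thomason's theorem [T], a dense stable subcategory is determined by the subgroup of $K_0$ which it defines. Thus $\lambda$ is essentially surjective. ∎

**Proposition 3.** *Let $N\in\mathcal B[t]$, and put $N_j=\mathrm{ev}_jN$ for $j=0,1$. There is a nilpotent endomorphism $\nu$ of an object of $\mu\mathcal B$ such that*
$$s([N_1]-[N_0])=\pm[1-\nu]\quad\text{in }K_1(\mu\mathcal B).$$

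*Proof.* The category $(\ell\mathcal B)[t]=\ell(\mathcal B[t])$ has trivial $K_0$. By Lemma 2, there are maps $a,b:X\to Y$ in $\ell\mathcal B$ with $N\simeq\operatorname{cofib}(a-tb)$. In particular
$$N_0\simeq\operatorname{cofib}(a),\qquad N_1\simeq\operatorname{cofib}(a-b).$$

The object $N$ vanishes in $(\mu\mathcal B)[t]$, so $a-tb$ is invertible there. Setting $t=0$ shows that $a$ is invertible in $\mu\mathcal B$. Put $\nu=a^{-1}b$. Then $1-t\nu$ is a unit in the polynomial ring $\pi_0\mathrm{map}_{\mu\mathcal B}(X,X)[t]$. Its inverse must be $\sum_jt^j\nu^j$, so $\nu$ is nilpotent.

It remains to apply the index formula, which we recall. Let $\Phi\simeq\Omega K(\mu\mathcal B)$ be the fibre of $K(\ell\mathcal B)\to K(\mu\mathcal B)$. A map $g:X\to Y$ in $\ell\mathcal B$ with cofibre in $\mathcal B$ defines a class $\langle g\rangle\in\pi_0\Phi$. It is given by $[Y]-[X]$ together with the path to zero that $g$ provides in $K(\mu\mathcal B)$.

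This class is additive in cofibre sequences of arrows and vanishes on identities. The cofibre sequence
$$(X=X)\to(X\xrightarrow{g}Y)\to(0\to\operatorname{cofib}g)$$
therefore gives $\langle g\rangle=s[\operatorname{cofib}g]$. For parallel maps $g$ and $g'$, the difference $\langle g'\rangle-\langle g\rangle$ is the loop formed by the two paths, namely $\pm[g^{-1}g']$. Now take $g=a$ and $g'=a-b$. ∎

### 3.2 Finite deformation retracts

**Definition 3.** A functor $i:\mathcal C\to\mathcal E$ in $\mathrm{Cat}$ is a *finite deformation retract* if the following hold.

1. The image of $i$ generates $\mathcal E$ as a thick subcategory, and $i$ has a right adjoint $i^!:\mathcal E\to\mathcal C$.
2. There are exact functors $r:\mathcal E\to\mathcal C$ and $h:\mathcal E\to\mathcal E[t]$ with
$$ri\simeq\mathrm{id},\qquad\mathrm{ev}_1h\simeq\mathrm{id},\qquad\mathrm{ev}_0h\simeq ir,\qquad hi\simeq i(-)[t].$$

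Both conditions are preserved by tensoring with any object of $\mathrm{Cat}$.

**Example 1.** Let $A$ be a graded ring spectrum which is perfect as a right $A_0$-module. Then base change along $A_0\to A$ is a finite deformation retract. Its right adjoint is restriction, which preserves perfect modules by hypothesis. The functor $r$ is base change along $A\to A_0$. The functor $h$ is base change along the coaction $A\to A\otimes\mathbb S[t]$, which multiplies $A_j$ by $t^j$.

**Example 2.** For any exact endofunctor $\alpha$ of $\mathcal C$, the functor $i:\mathcal C\to\mathrm{Nil}(\mathcal C;\alpha)$ given by $P\mapsto(P,0)$ is a finite deformation retract. We have $i^!(P,f)=\operatorname{fib}f$ and $r(P,f)=P$. The mapping spectra between generators are
$$\mathrm{map}(iP,iQ)=\mathrm{map}(P,Q)\oplus\Omega\,\mathrm{map}(P,\alpha Q).\tag{4}$$
By (4), the functor $\mathrm{Nil}(\mathcal C;\alpha)[t]\to\mathrm{Nil}(\mathcal C[t];\alpha[t])$ is an equivalence. So we may take $h(P,f)=(P[t],tf)$.

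The finiteness condition is used only in the next lemma.

**Lemma 3.** *Let $i:\mathcal C\to\mathcal E$ be a finite deformation retract, let $\mathcal D$ be compact, and put $\mathcal B=\mathrm{Fun}(\mathcal D,\mathcal E)$. For every $F\in\mathcal B$ there is an object $N\in\mathcal B[t]$ with $N_1\simeq F$ and $N_0\simeq irF$.*

*Proof.* Define $F_0=F$ and $F_{k+1}=\operatorname{cofib}(ii^!F_k\to F_k)$. The counit becomes split surjective after applying $i^!$, so each map $i^!F_k\to i^!F_{k+1}$ is null.

The extension of $i^!$ to Ind-completions preserves colimits. It is conservative because the image of $i$ generates. Hence $\operatorname{colim}_kF_k=0$ in $\mathrm{Fun}(\mathcal D,\mathrm{Ind}\,\mathcal E)$.

By Lemma 1(2), the map $F\to F_k$ is null for some $k$. Then $F$ is a retract of its fibre, which is an iterated extension of the functors $ii^!F_j$ with $j<k$.

It follows that $hF$ lies in the thick subcategory of $\mathrm{Fun}(\mathcal D,\mathcal E[t])$ generated by the constant objects $hii^!F_j\simeq(ii^!F_j)[t]$. By Lemma 1(3), this subcategory is contained in $\mathcal B[t]$. Take $N=hF$. ∎

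**Theorem 1.** *If $E$ is nil-invariant and $i:\mathcal C\to\mathcal E$ is a finite deformation retract, then $E^+(i)$ is an equivalence, with inverse $E^+(r)$.*

*Proof.* Put $H=E^c$. We claim that
$$s(x)=s((ir)_*x)\qquad\text{for every }x\in\pi_nH(\mathcal E).\tag{5}$$

Since $H$ is finitary, $x=F_*y$ for some compact $\mathcal D$, some $F:\mathcal D\to\mathcal E$ and some $y\in\pi_nH(\mathcal D)$. The functor $\mathcal Z\mapsto H(\mathcal D\otimes\mathcal Z)$ is finitary and additive. By (2), the class $y$ determines a natural map
$$\Sigma^nK(\mathcal Z)\to H(\mathcal D\otimes\mathcal Z).$$
By the Yoneda lemma, its restriction to $\mathcal Z^\simeq$ sends an object $Z$ to the image of $y$ under $-\otimes Z$.

Let $\mathcal B=\mathrm{Fun}(\mathcal D,\mathcal E)$. Apply this map to $\mathcal B\to\ell\mathcal B\to\mu\mathcal B$, and compose with the evaluation functor $\mathcal D\otimes\mathcal B\to\mathcal E$ and its tensor products with $\ell$ and $\mu$. We obtain a square which commutes up to sign:
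$$\begin{array}{ccc}K_0(\mathcal B)&\longrightarrow&\pi_nH(\mathcal E)\\ {\scriptstyle s}\downarrow&&\downarrow{\scriptstyle s}\\ K_1(\mu\mathcal B)&\longrightarrow&\pi_{n+1}H(\mu\mathcal E).\end{array}$$
The top map sends $[G]$ to $G_*y$. An object of $\mu\mathcal B$ defines a functor $\mathcal D\to\mu\mathcal E$, and the bottom map sends the class of an automorphism $u$ of that object to $u_*y$.

By Lemma 3 and Proposition 3, $s([F]-[irF])=\pm[1-\nu]$ with $\nu$ nilpotent. Hence
$$s(x-(ir)_*x)=\pm(1-\nu)_*y,$$
which is zero by Proposition 2. This proves (5).

Each $\mu^mi$ is again a finite deformation retract, so (5) holds at every stage of the colimit defining $E^+(\mathcal E)$. Thus $ir$ induces the identity on $\pi_*E^+(\mathcal E)$. Since $ri\simeq\mathrm{id}$, the theorem follows. ∎

### 3.3 Proofs of Theorems A, B and C

Let $E=\operatorname{fib}(K\to TC)$. By Proposition 1, $E^+=\operatorname{fib}(\mathbb K\to TC^+)$.

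*Proof of Theorem A.* All the functors in the statement are finitary, so we may assume that $A$ is perfect over $A_0$. By Example 1 and Theorem 1, $E^+(A)\to E^+(A_0)$ is an equivalence. This says that the square is cartesian.

Applying Theorem 1 to the other two functors in (3) gives
$$\widetilde{\mathbb K}(A)\otimes\mathbb Q\simeq\widetilde{(HC^-)}{}^+(A),\qquad\widetilde{HP}{}^+(A)=0.$$
The fibre sequence $\Sigma HC\to HC^-\to HP$ now gives the rational statement. ∎

*Proof of Theorem B.* Part (1) follows from (1) and Theorem A, with $\Sigma^{-1}M$ placed in weight one.

For part (2), the category $\mathcal G$ is generated by objects $A(j)$, $j\in\mathbb Z$, with
$$\mathrm{map}(A(j),A(k))=A_{k-j},\qquad\alpha A(j)=A(j+1).$$
Forgetting the grading identifies the orbit category $\mathcal G_{h\mathbb Z}$ with $\mathrm{Perf}(A)$. The twisted Bass–Heller–Swan theorem [KK, Theorem A] splits the assembly map and gives
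$$\mathbb K(A)\simeq\mathbb K(\mathcal G)_{h\mathbb Z}\oplus\Sigma\widetilde{\mathbb K}(\mathrm{Nil}(\mathcal G;\alpha))\oplus\Sigma\widetilde{\mathbb K}(\mathrm{Nil}(\mathcal G;\alpha^{-1})).$$

There are no maps $A(j)\to A(k)$ for $k<j$, so the $A(j)$ give a semiorthogonal decomposition of $\mathcal G$. Thus $\mathbb K(\mathcal G)=\bigoplus_{\mathbb Z}\mathbb K(A_0)$, with $\alpha$ shifting the summands. The first term is therefore $\mathbb K(A_0)$.

By (4), the mapping spectra between the generators of $\mathrm{Nil}(\mathcal G;\alpha^{-1})$ are $A_{k-j}\oplus\Omega A_{k-j-1}$. These vanish for $k<j$ and equal $A_0$ for $k=j$. So this category has the same semiorthogonal pieces as $\mathcal G$, and the last term vanishes.

By Example 2 and Theorem 1, the middle term is $\Sigma\widetilde{TC}{}^+(\mathrm{Nil}(\mathcal G;\alpha))$. ∎

*Proof of Theorem C.* By perfect complexes on $\mathbb P^n_R$ we mean $\mathrm{Perf}(\mathbb P^n_{\mathbb Z})\otimes_{\mathbb Z}\mathrm{Perf}(R)$, and similarly for $H_n$ and for supports. The coordinate embeddings $\mathbb P^{n-1}\to\mathbb P^n$ pull $H_n$ back to $H_{n-1}$. For any $F$ on $\mathrm{Cat}$ we thus have a semisimplicial spectrum
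$$L_nF(R)=\operatorname{cofib}\big(F(\mathbb P^n_R\text{ on }H_n)\to F(\mathbb P^n_R)\big),$$
which receives a map from the constant one on $F(R)$.

The complement of $H_n$ is the algebraic simplex $\Delta^n$. By localization, $L_n\mathbb K(R)=\mathbb K(R[\Delta^n])$, and the realization is $KH(R)$. It therefore suffices to show that $E^+(R)\to L_nE^+(R)$ is an equivalence for each $n$. This is clear for $n=0$.

For $n\ge1$, projection from $(1:0:\dots:0)$ identifies the complement of that point with the total space of $\mathcal O(1)$ over $H_n$. Complexes on this total space are pairs $(P,\ P\to P(1))$ on $H_n$. Hence
$$\mathrm{Perf}(\mathbb P^n_R\text{ on }H_n)\simeq\mathrm{Nil}(\mathrm{Perf}(H_{n,R});-\otimes\mathcal O(1)),$$
and $i$ corresponds to pushforward from $H_n$. By Theorem 1, we may replace $E^+(\mathbb P^n_R\text{ on }H_n)$ by $E^+(H_{n,R})$.

Beilinson's semiorthogonal decompositions identify the pushforward $E^+(H_{n,R})\to E^+(\mathbb P^n_R)$ with a map $E^+(R)^n\to E^+(R)^{n+1}$. By additivity, it sends the summand of $\mathcal O_{H_n}(j)$, for $1\le j\le n$, to $\mathcal O(j)-\mathcal O(j-1)$. The summand of $\mathcal O$ maps by an equivalence to the cofibre, as required. ∎

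### 3.4 Computing the $K$-theory of free algebras

*Proof of Theorem D(1).* Let $\Gamma$ be a directed graph with an integer degree on each edge. Consider the category freely generated by objects $P_v$, one for each vertex, and maps $\Sigma^{|e|}P_v\to P_{v'}$, one for each edge $e:v\to v'$. Let $\mathcal P(\Gamma)$ be its tensor product with $\mathrm{Perf}(R)$. Then
$$\mathrm{map}(P_v,P_{v'})=\bigoplus_\gamma\Sigma^{|\gamma|}R,$$
where $\gamma$ runs over the oriented paths from $v$ to $v'$. Put
$$\mathcal N(\Gamma)=\operatorname{cofib}\Big(\bigoplus_v\mathbb K(R)\to\mathbb K(\mathcal P(\Gamma))\Big).$$

By the universal property, the quotient of $\mathcal P(\Gamma)$ by $P_v$ is $\mathcal P(\Gamma\smallsetminus v)$. Localization gives a cofibre sequence
$$\widetilde{\mathbb K}(\mathrm{End}\,P_v)\to\mathcal N(\Gamma)\to\mathcal N(\Gamma\smallsetminus v).$$
By induction and passage to filtered colimits, $\mathcal N(\Gamma)=0$ if $\Gamma$ has no oriented cycle. If $\Gamma$ has exactly one simple oriented cycle, of total degree $d$, choose $v$ on it. Then $\mathrm{End}\,P_v=R[t_d]$, so $\mathcal N(\Gamma)\simeq\widetilde{\mathbb K}(R[t_d])$.

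Now let $\Gamma$ have one vertex and a loop of degree $d_i$ for each $i\in I$. Then $\mathcal N(\Gamma)=\widetilde{\mathbb K}(R\otimes T(M))$. The free group $G$ on $I$ acts freely on the universal cover $\widehat\Gamma$. For a subgroup $V\le G$ we have $\mathcal P(\widehat\Gamma)_{hV}\simeq\mathcal P(\widehat\Gamma/V)$. Since $\mathcal N(\widehat\Gamma)=0$, the spectrum $\mathcal N(\widehat\Gamma/V)$ is the cofibre of the assembly map
$$\mathbb K(\mathcal P(\widehat\Gamma))_{hV}\to\mathbb K(\mathcal P(\widehat\Gamma)_{hV}).$$

For free groups, the assembly map for the family of virtually cyclic subgroups is an equivalence with coefficients in any stable category with an action [BKW, Theorem 1.7]. The classifying space for that family is obtained from $EG$ by gluing $G/V$ along $G\times_VEV$, for one $V$ in each conjugacy class of maximal cyclic subgroups [LW, §2]. Consequently
$$\mathcal N(\Gamma)\simeq\bigoplus_V\mathcal N(\widehat\Gamma/V).$$

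The graph $\widehat\Gamma/V$ is a circle with trees attached. The circle spells the cyclic reduction of a generator of $V$. It is an oriented cycle exactly when one of the two generators is conjugate to a word without inverses. The conjugacy classes of such $V$ correspond bijectively to primitive necklaces. This proves the decomposition.

Finally, let $R$ be regular noetherian and $d\le0$. The category $\mathrm{Perf}(R)$ has a bounded t-structure with noetherian heart, and $\Sigma^d$ is left t-exact. So $\widetilde{\mathbb K}(R[t_d])=0$ by [KK, Theorem B and Corollary C], which rest on the dévissage theorem of [BL]. ∎

**Lemma 4.** *For every spectrum $M$, there is an equivalence*
$$\widetilde{\mathbb K}(T(M))\otimes\mathbb Q\simeq\widetilde{\mathbb K}(\mathbb Q\otimes T(M))\otimes\mathbb Q.$$

*Proof.* For $\mathcal Y\in\mathrm{Cat}$, write $\mathcal Y_{\mathbb Q}=\mathcal Y\otimes\mathrm{Perf}(\mathbb Q)$. The additive category $(\mathcal Y_{\mathbb Q})^\oplus$ is obtained from $\mathcal Y^\oplus$ by rationalizing the mapping spectra and completing under retracts. Neither operation changes $HC$.

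The functors $S_n$ and $\mu$ commute with $(-)_{\mathbb Q}$, and $HC^S$ is finitary. Hence $HC^+(\mathcal Y)\simeq HC^+(\mathcal Y_{\mathbb Q})$ for all $\mathcal Y$. By (1) and Theorem A, the two sides of the lemma are $\Sigma^2\widetilde{HC}{}^+$ of $\mathbb S\oplus\Sigma^{-1}M$ and of its rationalization. ∎

*Proof of Theorem D(2).* Choose a homogeneous basis of $H_*(M;\mathbb Q)$, indexed by $I$. By Lemma 4 and part (1),
$$\widetilde{\mathbb K}(T(M))\otimes\mathbb Q\simeq\bigoplus_{|w|\ge1}\widetilde{\mathbb K}(\mathbb Q[t_{|w|}])\otimes\mathbb Q .$$
For $d\ge1$, Lemma 4 and the theorem of [CCGH] and [O], applied to $X=S^d$, give
$$\widetilde{\mathbb K}(\mathbb Q[t_d])\otimes\mathbb Q\simeq\Sigma\bigoplus_{k\ge1}\big((\Sigma^d\mathbb Q)^{\otimes k}\big)_{hC_k}.$$

On the other hand, $H_*(M;\mathbb Q)^{\otimes q}$ has a basis of words of length $q$. Each $C_q$-orbit of words has the form $w^k$ for a unique primitive necklace $w$, and its stabilizer is $C_k$. Therefore
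$$\bigoplus_{q\ge1}(M^{\otimes q})_{hC_q}\otimes\mathbb Q\simeq\bigoplus_w\bigoplus_{k\ge1}\big((\Sigma^{|w|}\mathbb Q)^{\otimes k}\big)_{hC_k}.$$
The summand indexed by $(w,k)$ lies in degree $k|w|$. Applying $\tau_{\ge1}$ keeps exactly the summands with $|w|\ge1$. ∎

**Remark.** The finiteness hypothesis in Theorem A cannot be dropped. For $A=\mathbb Q[x]$ we have $\widetilde{\mathbb K}(A)=0$, while Proposition 1 gives $\pi_0\widetilde{HC}{}^+(A)=x\mathbb Q[x]$. We do not know whether the square of Theorem A is cartesian for $R\oplus M$ when $M$ is an arbitrary bimodule. Theorem B(2) computes the $K$-theory of such an extension by passing to its graded modules.
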